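\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sign}{sign}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Harvey--Lawson cone has least density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every special Lagrangian cone in $\C^3$ other than a plane has density at least $\pi/\sqrt3$, with equality only for the Harvey--Lawson $T^2$-cone. The same holds for associative cones in $\R^7$. No regularity, symmetry or topological assumption is made. We also prove that a simple pseudoholomorphic curve in $S^6$ of area $2\pi d$ has genus at most $(d-1)(d-2)/2$, and that genus at least two forces area greater than $8\pi$.
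\end{abstract}

\maketitle

\section{Introduction}

A closed oriented minimal Lagrangian surface in $\C P^2$ lifts, after a covering of degree at most three, to a special Legendrian surface in $S^5$. The cone over the lift is special Lagrangian in $\C^3$. Dorfmeister, Kobayashi and Ma \cite{DKM} describe the lifts, frames and integrable structure of these surfaces. The cones are the local models for singularities of special Lagrangian $3$-folds, and there are very many of them \cite{CM,HK,HOP}. A basic problem is therefore to identify the simplest ones \cite{Joyce,Haskins}. We solve it for the measure of complexity that governs regularity theory, the density.

Write $\R^7=\R\oplus\C^3$. An \emph{associative cone} is a nonzero, dilation-invariant, locally integral $3$-current $C$ without boundary which is calibrated by the associative $3$-form. Those supported in $\C^3$ are the \emph{special Lagrangian cones} \cite{HL}. The density $\Theta(C)$ is the area of the link, with multiplicity, divided by $4\pi$. The \emph{Harvey--Lawson cone} is the cone over the flat torus
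\[
\mathbb T=\{z\in\C^3:\ |z_1|=|z_2|=|z_3|=1/\sqrt3,\ \ z_1z_2z_3>0\},
\qquad \Area(\mathbb T)=4\pi^2/\sqrt3 .
\]

\begin{mainthm}\label{A}
Let $C$ be an associative cone in $\R^7$. Exactly one of the following holds.
\begin{enumerate}
\item $C$ is a plane of multiplicity one, and $\Theta(C)=1$.
\item $C$ is $G_2$-congruent to the Harvey--Lawson cone with multiplicity one, and $\Theta(C)=\pi/\sqrt3=1.81379\ldots$
\item $\Theta(C)>1.817$.
\end{enumerate}
If $C$ is special Lagrangian, the congruence in \textup{(2)} can be taken in $\mathrm{SU}(3)$.
\end{mainthm}

In particular, up to $\mathrm U(3)$, the torus $\mathbb T$ is the unique surface of least area among closed connected minimal Legendrian surfaces in $S^5$ that are not totally geodesic. The theorem also gives the optimal density threshold for regularity.

\begin{corollary}\label{reg}
Consider a special Lagrangian integral current in a Calabi--Yau $3$-fold, or an associative integral current in a $G_2$-manifold. Every interior point of density less than $\pi/\sqrt3$ is a smooth point. Every interior singular point of density at most $1.817$ is an isolated singularity, and its unique tangent cone is a Harvey--Lawson cone.
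\end{corollary}

\subsection*{Previous results}
The analogue of Theorem~\ref{A} for minimal surfaces in $S^3$ is due to Marques and Neves \cite{MN}. In higher codimension, Cheng, Li and Yau \cite{CLY} proved a non-sharp area gap above $4\pi$. For minimal tori, the recent solution of the Willmore conjecture in $S^n$ \cite{WillSn} gives $\Theta\ge\pi/2$.

Haskins \cite{Haskins} proved that the Harvey--Lawson cone is the only stable special Lagrangian $T^2$-cone. He also bounded the area of the link below by a linear function of the spectral genus, and estimated it for $S^1$-invariant tori.

The recent proof of the Lagrangian Montiel--Urbano conjecture \cite{WillCP} shows that the Clifford torus has least area among orientable minimal Lagrangian surfaces of positive genus in $\C P^2$. This gives $\Theta\ge\pi/\sqrt3$ for smooth links that are invariant under multiplication by $e^{2\pi i/3}$. For general links it loses a factor of three.

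Quadratic bounds for the genus of a simple pseudoholomorphic curve in terms of its area, with a constant depending on the ambient manifold, were recently proved in \cite{Genus}; see also \cite{Zhang}.

\subsection*{The proof}
It rests on three results of independent interest. For a surface in a unit sphere we write $\Theta=\Area/4\pi$. Eigenvalues are those of $-\Delta$ for the induced metric, counted with multiplicity.

\begin{mainthm}\label{B}
A closed connected simple pseudoholomorphic curve of genus $g$ in $S^6$ satisfies
\[
g\le(\Theta-1)(2\Theta-1),
\]
with equality only for a totally geodesic sphere. If the curve is hyperelliptic, then $\Theta>\frac23(g+1)$. In particular, $g\ge2$ implies $\Area>8\pi$.
\end{mainthm}

With $d=\Area/2\pi$, the first inequality reads $g\le(d-1)(d-2)/2$. The quadratic order is optimal, by the examples of Heller, Ouyang and Pedit \cite{HOP}. As in \cite{Genus,Zhang}, the proof works with pairs of points on the curve. Its new ingredient is an octonionic two-point inequality, which gives constants good enough to exclude every $g\ge2$ when $\Theta\le2$.

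\begin{mainthm}\label{C}
On an immersed special Legendrian torus in $S^5$, the eigenvalue $2$ has multiplicity at least six. If it has multiplicity exactly six, then the number of eigenvalues in $[0,2)$ is odd.
\end{mainthm}

\begin{mainthm}\label{D}
If a closed connected immersed minimal surface in a unit sphere has $m$ eigenvalues in $(0,2]$, then
\[
\Theta>\frac{56+21m}{123.26}.
\]
In particular, $m\ge8$ implies $\Theta>1.817$.
\end{mainthm}

By a theorem of El Soufi and Ilias, a non-flat minimal torus has an eigenvalue in $(0,2)$. One such eigenvalue is not enough for Theorem~\ref{D} to reach $\pi/\sqrt3$. Theorem~\ref{C}, which uses the integrable structure, supplies a second.

We do not claim that the gap constant $1.817$ is optimal. We leave open whether a non-flat special Legendrian torus can have area at most $8\pi$.

\section{Conventions}

Let $\times$ be the cross product of $\R^7$. The almost complex structure of $S^6$ is $J_xv=x\times v$. A surface in $S^6$ is pseudoholomorphic exactly when its cone is associative. The pseudoholomorphic curves in $S^5=S^6\cap\C^3$ are the special Legendrian surfaces.

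A nonconstant pseudoholomorphic map $F:\Sigma\to S^6$ from a closed connected Riemann surface is a conformal branched minimal immersion. It is \emph{simple} if it does not factor through a branched cover of degree greater than one. A simple curve has finitely many branch points and finitely many pairs $x\ne y$ with $F(x)=F(y)$ \cite[Appendix~E]{MS}.

We often write $x$ for $F(x)$. On any minimal surface in a unit sphere, for a fixed unit vector $y$, the function $t=\ip xy$ satisfies
\begin{equation}\label{t}
\Delta t=-2t,\qquad |\nabla t|^2=1-t^2-|y^\perp|^2 .
\end{equation}
Here $y^\perp$ is the component of $y$ orthogonal to $\R x\oplus T_x\Sigma$.

\section{Area and genus}

Let $F:\Sigma\to S^6$ be a simple curve. Put $X=\Sigma\times\Sigma$, and let $\omega_1,\omega_2$ be the pullbacks of the induced area form from the two factors. We use $dd^c=2i\partial\bar\partial$, so that $dd^cf=\Delta f\,dA$ on a surface. Put
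\[
t=\ip xy,\qquad \delta=1-t=\tfrac12|x-y|^2,\qquad
\Omega=dd^c\log\delta+\tfrac32(\omega_1+\omega_2).
\]

\begin{lemma}\label{two}
Wherever $\delta>0$ and neither $x$ nor $y$ is a branch point, the $(1,1)$-form $\Omega$ is positive definite and
\[
\Omega\wedge\Omega\ge\tfrac12\,\omega_1\wedge\omega_2 .
\]
If equality holds at all such points, then $F$ is totally geodesic.
\end{lemma}

\begin{proof}
Put $p_1=|y^\perp|^2/\delta^2$, with the normal component taken at $x$. Define $p_2$ by exchanging $x$ and $y$. By \eqref{t},
\[
\Delta_x\log\delta=\frac{2t}{\delta}-\frac{1-t^2-|y^\perp|^2}{\delta^2}=p_1-1,
\qquad \Delta_y\log\delta=p_2-1 .
\]
Let $R$ be the reflection $Rv=v-\delta^{-1}\ip{v}{x-y}(x-y)$, which exchanges $x$ and $y$. For $e\in T_x\Sigma$ and $f\in T_y\Sigma$, the mixed second derivative of $\log\delta$ is
\[
-\frac{\ip ef}{\delta}-\frac{\ip ey\ip xf}{\delta^2}=-\frac{\ip e{Rf}}{\delta}.
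\]
On the K\"ahler product we have $dd^c\psi(\xi,J\xi)=\nabla^2\psi(\xi,\xi)+\nabla^2\psi(J\xi,J\xi)$. Hence, for $\xi=(e,f)$,
\[
\Omega(\xi,J\xi)=(p_1+\tfrac12)|e|^2+(p_2+\tfrac12)|f|^2-2B(e,f),
\qquad
B(e,f)=\frac{\ip e{Rf}+\ip{J_xe}{RJ_yf}}{\delta}.
\]
If $b$ is the maximum of $B$ on pairs of unit vectors, then
\begin{equation}\label{det}
\Omega\wedge\Omega=2\big((p_1+\tfrac12)(p_2+\tfrac12)-b^2\big)\,\omega_1\wedge\omega_2 .
\end{equation}

We estimate $b$. By continuity we may assume $y\ne-x$. Write $y=tx+\sqrt{1-t^2}\,n$ with $n\perp x$. The space $W=\operatorname{span}(x,n,x\times n)$ is closed under the cross product. So $J_x$ and $J_y$ respect the splitting $\R^7=W\oplus W^\perp$. Write $e=e'+e''$ and $f=f'+f''$ accordingly.

The reflection $R$ is an orientation-reversing isometry of the pseudoholomorphic sphere $W\cap S^6$. Therefore $RJ_yf'=-J_xRf'$, and the $W$-components cancel in $B$. Since $R$ is the identity on $W^\perp$,
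\[
\delta\,B(e,f)=\ip{e''}{(1-J_xJ_y)f''}.
\]
On $W^\perp$ the maps $J_x,J_y$ are skew and orthogonal. Polarizing the identity $v\times(v\times f'')=-|v|^2f''$ for $v\in W$ gives $J_xJ_y+J_yJ_x=-2t$ there. Thus
\begin{equation}\label{cliff}
|(1-J_xJ_y)f''|^2=2(1+t)|f''|^2 .
\end{equation}

Let $e,f$ be unit vectors. Since $e,J_xe$ is an orthonormal basis of $T_x\Sigma$, the projection of $n$ to $T_x\Sigma$ has squared length $\ip ne^2+\ip{J_xn}e^2=|e'|^2$. Hence $|y^\perp|^2=(1-t^2)|e''|^2$. Arguing in the same way at $y$, we get
\[
p_1=\frac{(1+t)|e''|^2}{\delta},\qquad p_2=\frac{(1+t)|f''|^2}{\delta}.
\]
Now \eqref{cliff} and $2=(1+t)+\delta$ give
\begin{equation}\label{key}
b^2\le\frac{2(1+t)|e''|^2|f''|^2}{\delta^2}
=p_1p_2+\frac{p_1|f''|^2+p_2|e''|^2}{2}
\le p_1p_2+\frac{p_1+p_2}{2}.
\end{equation}
With \eqref{det}, this proves the inequality and the positivity.

When $y$ is close to $x$ on $\Sigma$, the secant is nearly tangent, so $|e''|,|f''|<1$. Equality in \eqref{key} then forces $p_1=0$. So an open piece of the curve lies in the $3$-plane $\R x\oplus T_x\Sigma$. By analyticity, the whole curve does.
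\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $D\subset X$ be the diagonal. Let $\sigma$ be the canonical section of $\mathcal O(D)$, and fix a smooth Hermitian norm on this bundle.

We claim that $h=\delta/\|\sigma\|^2$ extends to a $C^{1,1}$ function on $X$. In a local coordinate $w$, expand $\delta=\frac12|F(w+\zeta)-F(w)|^2$ in $\zeta,\bar\zeta$. Conformality gives $F_w\cdot F_w=0$ and $F_w\cdot F_{ww}=0$ for the complex bilinear product. So the monomials $\zeta^2,\bar\zeta^2,\zeta^3,\bar\zeta^3$ do not occur, and
\[
\delta=|\zeta|^2\big(|F_w|^2+\Re(c(w)\zeta)\big)+r(w,\zeta),
\]
where $c,r$ are smooth and $r$ vanishes to order four on $\zeta=0$. The quotient $r/|\zeta|^2$ is $C^{1,1}$, which proves the claim. Since $F$ is simple, the zero set $Z$ of $h$ is finite.

By the Poincar\'e--Lelong formula, $\Omega=\gamma+dd^c\log h$ off $D\cup Z$, where $\gamma$ is a smooth closed $(1,1)$-form on $X$ with
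\[
[\gamma]=4\pi\big(\tfrac32\Theta\,(E_1+E_2)-D\big).
\]
Here $E_1,E_2$ are the fibre classes. From $E_i^2=0$, $E_1\cdot E_2=E_i\cdot D=1$ and $D^2=2-2g$ we get
\[
[\gamma]^2=32\pi^2\big((\tfrac32\Theta-1)^2-g\big).
\]

We regularize at $Z$, which is empty if $F$ is an embedding. Near a point of $Z$ write $\gamma=dd^c\rho$. By Lemma~\ref{two}, $v=\rho+\log h$ is plurisubharmonic on a punctured neighbourhood, and it tends to $-\infty$ at the puncture. Replace $v$ by $\chi_k(v)$, where $\chi_k$ is smooth, convex, constant near $-\infty$, and the identity on $[-k,\infty)$. For large $k$ this gives nonnegative forms
\[
\Omega_k=\gamma+dd^c\psi_k,\qquad \psi_k\in C^{1,1}(X)\cap C^\infty(X\setminus D).
\]
They agree with $\Omega$ outside neighbourhoods that shrink to $Z$. Approximating $\psi_k$ in $W^{2,2}$ by smooth functions shows that $\int_X\Omega_k^2=[\gamma]^2$. Letting $k\to\infty$ and using Lemma~\ref{two},
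\[
[\gamma]^2\ge\int_{X\setminus(D\cup Z)}\Omega^2\ge\tfrac12(4\pi\Theta)^2 .
\]
This says $g\le(\frac32\Theta-1)^2-\frac14\Theta^2=(\Theta-1)(2\Theta-1)$. The equality case follows from Lemma~\ref{two}.

If $\Sigma$ is hyperelliptic, let $\Gamma\subset X$ be the graph of the involution. Then $\Gamma\cdot E_i=1$ and $\Gamma\cdot D=2g+2$. For large $k$, the form $\Omega_k|_\Gamma$ is nonnegative, and it is positive on an open set. Since $\psi_k|_\Gamma$ is $C^{1,1}$,
\[
0<\int_\Gamma\Omega_k=[\gamma]\cdot\Gamma=4\pi(3\Theta-2g-2).
\]
Every curve of genus two is hyperelliptic, so $g=2$ gives $\Theta>2$. If $g\ge3$, then $(\Theta-1)(2\Theta-1)>3$, and again $\Theta>2$.
\end{proof}

\section{The parity theorem for tori}

Let $F:\C/\Lambda\to S^5$ be a conformal special Legendrian immersion with metric $2e^u|dw|^2$. The vectors $F,F_w,F_{\bar w}$ form a Hermitian orthogonal basis of $\C^3$. The frame equations of \cite[\S1.4]{DKM}, in the minimal Lagrangian case, read
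\[
F_{w\bar w}=-e^uF,\qquad
F_{ww}=u_wF_w+Qe^{-u}F_{\bar w},\qquad
F_{\bar w\bar w}=u_{\bar w}F_{\bar w}-\bar Qe^{-u}F_w .
\]
Here $Q$ is holomorphic and $u_{w\bar w}=|Q|^2e^{-2u}-e^u$. On a torus $Q$ is constant, and integrating the last equation shows $Q\ne0$. We rescale $w$ so that
\begin{equation}\label{tz}
Q=-i,\qquad u_{w\bar w}=e^{-2u}-e^u .
\end{equation}

Write $\partial=\partial_w$ and $q=u_{ww}+u_w^2$, and define
\[
L=-4(\partial\bar\partial+e^u),\qquad
P=(\partial+u_w)(\partial-u_w)\partial=\partial^3-q\,\partial .
\]
The real operator $L$ is symmetric for the flat measure, and its quadratic form is $\int(|\nabla f|^2-2f^2)\,dA$. So its kernel $K$ on the torus is the eigenspace of the eigenvalue $2$. Its number $N$ of negative eigenvalues is the number of eigenvalues of $-\Delta$ in $[0,2)$.

The operator $P$ is familiar from the Novikov--Veselov hierarchy \cite{VN}. We verify the identities that we need. Let $P^\tp$ be the formal transpose of $P$ for the flat measure, and let $\bar P$ be the conjugate operator.

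\begin{lemma}\label{lax}
\begin{enumerate}
\item $LP=-P^\tp L$.
\item $\bar PP\psi=-\psi$ for every solution of $L\psi=0$ on $\C$.
\item $PF=\bar PF=iF$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $V=e^u$. Then $V_{ww}=qV$, and \eqref{tz} gives $q_{\bar w}=-3V_w$. Hence
\begin{align*}
[\partial\bar\partial+V,P]
&=-(q_{\bar w}+3V_w)\partial^2-(q_{w\bar w}+3V_{ww})\partial
-q_w\partial\bar\partial-V_{www}+qV_w\\
&=-q_w(\partial\bar\partial+V).
\end{align*}
So $LP=(P-q_w)L=-P^\tp L$.

(2) Put $\chi=(\partial-u_w)\psi_w$, so that $P\psi=(\partial+u_w)\chi$. From $\psi_{w\bar w}=-e^u\psi$ and \eqref{tz} we get $\chi_{\bar w}=-e^{-2u}\psi_w$, and then
\[
\bar\partial P\psi=(\partial+u_w)\chi_{\bar w}+u_{w\bar w}\chi=-e^u\chi .
\]
Applying $\bar\partial-u_{\bar w}$ gives $e^{-u}\psi_w$. Applying $\bar\partial+u_{\bar w}$ to that gives $-\psi$.

(3) The frame equations give $PF=-QF$ and $P\bar F=Q\bar F$.
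\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $A=\frac12(P+\bar P)$. This is a real operator with $LA=-A^\tp L$ and $AF=iF$. Suppose $\Re\sum c_jF_j=0$ with $c\in\C^3$. Applying $A$ gives $\Im\sum c_jF_j=0$. Since $F,F_w,F_{\bar w}$ is a basis, $c=0$. So the six real coordinates of $F$ are independent, and $\dim K\ge6$.

Let $\Delta_0=4\partial\bar\partial$. Consider operators on the torus of the form $-\Delta_0$ plus real lower order terms. Such an operator has finitely many eigenvalues in any left half-plane, and these stay bounded when the coefficients do. For an invertible operator $S$ of this form, put $\varepsilon(S)=(-1)^{n(S)}$, where $n(S)$ is the total algebraic multiplicity of its negative real eigenvalues. Non-real eigenvalues come in conjugate pairs. So $\varepsilon$ is constant along continuous paths of invertible operators.

Choose a unit vector $\nu\in\R^2=\C$ parallel to a nonzero vector of $\Lambda$, and let $\ell(w)=\nu\cdot w$ be the corresponding real linear function. We study the family
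\[
L_s=e^{-s\ell}Le^{s\ell}=-\Delta_0-2s\,\partial_\nu-s^2-4e^u
\]
on $\Lambda$-periodic functions.

\smallskip
\emph{Step 1: $\varepsilon(L_s)=-1$ for some large $s$.}
Without the potential $-4e^u$, the operator is diagonal in the Fourier basis. Its eigenvalues are
\[
|k|^2-s^2-2is\,k\cdot\nu,\qquad k\in\Lambda^*=\{k:\ k\cdot\Lambda\subset2\pi\Z\}.
\]
The numbers $k\cdot\nu$ form a discrete group, and $\{k\in\Lambda^*:k\cdot\nu=0\}=\Z k_0$ with $k_0\neq0$. Take $s=(j+\frac12)|k_0|$ with $j$ a positive integer. Exactly $2j+1$ of the eigenvalues are real and negative. All of them have modulus at least $cs$, with $c>0$ independent of $j$. For large $j$ we can therefore switch on the bounded potential through invertible operators. Hence $\varepsilon(L_s)=-1$.

\smallskip
\emph{Step 2: $\varepsilon(L_s)=-1$ for every real $s$ at which $L_s$ is invertible.}
By Step~1 and analytic Fredholm theory, $L_s$ is invertible outside a discrete set. Let $s_0$ be a real point of that set. For $s$ near $s_0$, let $\Pi_s$ be the Riesz projection of $L_s$ for a small circle around $0$. It has finite rank and is holomorphic in $s$ \cite[Ch.~VII]{Kato}. Let $K_s$ be its range, and put $M_s=L_s|_{K_s}$. For real $s\ne s_0$ near $s_0$,
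\begin{equation}\label{sign}
\varepsilon(L_s)=(-1)^{n(L_{s_0})}\sign\det M_s .
\end{equation}
It suffices to show that $\det M_s$ vanishes to even order at $s_0$.

Consider the finite principal parts
\[
\phi(s)=\sum_{j\ge0}j!\,\phi_j\,(s-s_0)^{-j-1},
\]
with smooth periodic complex coefficients $\phi_j$, for which $L_s\phi(s)$ is holomorphic at $s_0$. The operator $L_s$ is holomorphically invertible on $\ker\Pi_s$. So the Smith normal form of $M_s$ shows that these principal parts form a space of dimension $\operatorname{ord}_{s_0}\det M_s$.

The powers of $\ell$ are linearly independent over the periodic functions. Hence the map $\phi\mapsto\operatorname{Res}_{s_0}e^{s\ell}\phi(s)$ identifies this space with
\[
\mathcal E=\Big\{\psi=e^{s_0\ell}\sum_{j}\ell^j\phi_j\ \text{(finite sum)}:\ \phi_j\text{ periodic},\ L\psi=0\text{ on }\C\Big\}.
\]
The space $\mathcal E$ is invariant under complex conjugation, because $s_0$ is real. It is invariant under $P$ by Lemma~\ref{lax}(1). By Lemma~\ref{lax}(2), the antilinear map $\psi\mapsto\overline{P\psi}$ of $\mathcal E$ has square $-1$. So $\mathcal E$ is a quaternionic vector space, and its complex dimension is even.

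\smallskip
\emph{Step 3: if $\dim K=6$, then $\det M_s>0$ for small real $s\ne0$.}
Take $s_0=0$, and work with real functions. Put
\[
\alpha_s=\Pi_s\,e^{-s\ell}Ae^{s\ell}|_{K_s},\qquad
\beta_s=-\Pi_s\,e^{-s\ell}A^\tp e^{s\ell}|_{K_s}.
\]
These endomorphisms of $K_s$ are continuous in $s$, by elliptic regularity. Since $LA=-A^\tp L$ and $\Pi_s$ commutes with $L_s$,
\begin{equation}\label{inter}
M_s\alpha_s=\beta_sM_s .
\end{equation}
The space $K_0=K$ is spanned by the coordinates of $F$, so $\alpha_0^2=-1$. The projection $\Pi_0$ is orthogonal, so $\beta_0=-\alpha_0^\tp$. Thus $\alpha_s$ and $\beta_s$ have no real eigenvalues for small $s$.

A real endomorphism without real eigenvalues determines a complex structure, equal to $i$ on its generalized eigenspaces for the upper half-plane. It therefore determines an orientation, which varies continuously with the endomorphism. The positive definite map $G=1+\alpha_0^\tp\alpha_0$ satisfies
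\[
G\alpha_0=\alpha_0-\alpha_0^\tp=\beta_0G .
\]
So $\alpha_0$ and $\beta_0$ determine the same orientation, and so do $\alpha_s$ and $\beta_s$. By \eqref{inter}, $M_s$ preserves this orientation when it is invertible. This proves Step~3.

\smallskip
Now \eqref{sign} at $s_0=0$, together with Steps 2 and 3, gives $(-1)^N=-1$.
\end{proof}

\section{Small eigenvalues force large area}

Let $F:\Sigma\to S^n$ be a closed connected immersed minimal surface. Let $0=\lambda_0<\lambda_1\le\cdots$ be its eigenvalues, with real orthonormal eigenfunctions $f_i$. We bound the heat trace from above and from below. The upper bound is the comparison of Cheng, Li and Yau \cite{CLY}, and we include its short proof.

\begin{lemma}\label{heat}
For $\tau>0$,
\[
\sum_ie^{-\tau\lambda_i}\le\Theta\sum_{k\ge0}(2k+1)e^{-k(k+1)\tau}.
\]
\end{lemma}

\begin{proof}
Let $h_\tau(t)$ be the heat kernel of the unit $2$-sphere, written as a function of the cosine $t$ of the distance. It satisfies $\partial_\tau h=(1-t^2)h''-2th'$. Differentiating its Legendre expansion twice shows that $h''_\tau$ is a positive multiple of the heat kernel of $S^6$. So $h_\tau''>0$.

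Fix $y\in\Sigma$. By \eqref{t},
\[
(\partial_\tau-\Delta_x)\,h_\tau(\ip xy)=h_\tau''\,|y^\perp|^2\ge0 .
\]
By Gaussian asymptotics, $h_\tau(\ip xy)\,dA(x)$ converges as $\tau\to0$ to the sum of the unit point masses on $F^{-1}(F(y))$. By the maximum principle, $h_\tau(\ip xy)$ dominates the heat kernel of $\Sigma$. Set $x=y$ and integrate.
\end{proof}

We use $\tau=\frac12\log2$. The sum on the right is then
\[
1+\tfrac32+\tfrac58+\tfrac7{64}+\tfrac9{1024}+\tfrac{11}{32768}+\cdots<3.2436,
\]
and so
\begin{equation}\label{upper}
\mathcal Z:=\sum_i2^{-\lambda_i/2}<3.2436\,\Theta .
\end{equation}

For the lower bound we use the commutator sum rules of \cite{HS,EHI}. Put
\[
w_{ij}=\Big|\int_\Sigma F\,f_if_j\,dA\Big|^2=w_{ji}\ge0 .
\]
We have $(-\Delta-\lambda_i-2)(f_iF)=-2\,dF(\nabla f_i)$, and this vector is pointwise orthogonal to $f_iF$. Parseval's identity gives
\[
\sum_jw_{ij}=1,\qquad
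\sum_jw_{ij}(\lambda_j-\lambda_i-2)=0,\qquad
\sum_jw_{ij}(\lambda_j-\lambda_i-2)^2=4\lambda_i .
\]
Hence, for all real $a,b$,
\begin{equation}\label{sum}
\sum_jw_{ij}(\lambda_j-a)(\lambda_j-b)=4\lambda_i+(\lambda_i+2-a)(\lambda_i+2-b).
\end{equation}
Define
\[
\kappa(\lambda,\mu)=2^{-\lambda/2}\,\frac{(\mu-\lambda-4)(\mu-\lambda-9)}{4\lambda+14},
\qquad
r(\lambda)=\frac{(\lambda-2)(9-\lambda)}{38}.
\]
Then \eqref{sum} gives
\begin{equation}\label{sums}
\sum_jw_{ij}\,\kappa(\lambda_i,\lambda_j)=2^{-\lambda_i/2},
\qquad
\sum_jw_{ij}\,r(\lambda_j)=\frac{\lambda_i(3-\lambda_i)}{38}.
\end{equation}

\begin{lemma}\label{calc}
\begin{enumerate}
\item If $\lambda,\mu\ge2$, then $\kappa(\lambda,\mu)+\kappa(\mu,\lambda)\ge0$.
\item If $\lambda\ge2\ge\mu$, then $\kappa(\lambda,\mu)\ge r(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $d=\mu-\lambda\ge0$. Both terms are nonnegative unless $4<d<9$. Since $(4\lambda+14)/(4\mu+14)\ge11/(2d+11)$, it suffices to prove on $(4,9)$ that
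\[
U(d):=2^{d/2}(d-4)(9-d)\ \le\ V(d):=\frac{11(d+4)(d+9)}{2d+11}.
\]
The function $V$ is increasing, with $V(4)>60$, $V(6)>71$ and $V(7)>77$. The function $U$ is log-concave with $U'(7)>0$, so it increases on $(4,7]$. We have $U(6)=48$ and $U(7)<68$, which settles $(4,7]$. Finally, $U(7.5)<70.7$ and $-0.035<(\log U)'(7.5)<0$. So $U<70.7\,e^{0.0175}<72$ on $[7,9)$.

(2) We have $\kappa(\lambda,\mu)\ge\kappa(\lambda,2)>0$. So it suffices to prove on $(2,9)$ that
\[
Y(\lambda):=2^{\lambda/2}\,\frac{(\lambda-2)(9-\lambda)(4\lambda+14)}{(\lambda+2)(\lambda+7)}\le38 .
\]
The function $Y$ is log-concave, because $(\lambda-2)/(\lambda+2)$, $(4\lambda+14)/(\lambda+7)$ and $9-\lambda$ are. Direct evaluation gives
\[
Y(6.8)<37.82,\qquad 0<(\log Y)'(6.8)<0.012,\qquad (\log Y)'(7)<0 .
\]
The maximum thus lies in $[6.8,7]$, and it is less than $37.82\,e^{0.0024}<38$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
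Let $I=\{i:0<\lambda_i\le2\}$ and $H=\{j:\lambda_j>2\}$. Since $-\Delta F=2F$, we have $w_{0j}=0$ unless $\lambda_j=2$. In particular $\sum_{i\in I}w_{i0}=1$.

Sum the first identity of \eqref{sums} over $H$. The double series converges absolutely, because $\kappa(\lambda,\mu)\ge-2^{-\lambda/2}$. By the symmetry of $w_{ij}$ and Lemma~\ref{calc}(1), the terms with both indices in $H$ have nonnegative sum. Lemma~\ref{calc}(2) then gives
\[
\sum_{j\in H}2^{-\lambda_j/2}
\ge\sum_{i\in I}\sum_{j\in H}w_{ij}\,\kappa(\lambda_j,\lambda_i)
\ge\sum_{i\in I}\sum_{j\in H}w_{ij}\,r(\lambda_j).
\]
Now $r\le0$ on $(0,2]$ and $r(0)=-18/38$. By the second identity of \eqref{sums}, the last sum is at least
\[
\frac{18}{38}+\sum_{i\in I}\frac{\lambda_i(3-\lambda_i)}{38}.
\]
Therefore
\[
\mathcal Z\ge\frac{56}{38}+\sum_{i\in I}\Big(2^{-\lambda_i/2}+\frac{\lambda_i(3-\lambda_i)}{38}\Big).
\]
Each summand is at least $21/38$. Indeed, for $1\le\lambda_i\le2$ its two terms are at least $\frac12$ and $\frac2{38}$, and for $\lambda_i<1$ its first term exceeds $2^{-1/2}$. So $\mathcal Z\ge(56+21m)/38$. The theorem follows from \eqref{upper}, since $38\cdot3.2436<123.26$ and $224/123.26>1.817$.
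\end{proof}

\section{Proof of Theorem~\ref{A}}

We use two classical results.
\begin{itemize}
\item (Calabi \cite{Calabi}.) A minimal immersion of $S^2$ into a unit sphere is totally geodesic or has area at least $12\pi$.
\item (El Soufi--Ilias \cite{EI}.) If a torus is minimally immersed in a unit sphere with $\lambda_1=2$, then it is a square or an equilateral flat torus. In particular, $\lambda_1$ has multiplicity $4$ or $6$.
\end{itemize}

Let $C$ be an associative cone with $\Theta(C)\le1.817$.

\smallskip
\emph{The link is smooth and connected.}
By monotonicity, the density of $C$ at every point is at most $\Theta(C)<2$. A tangent cone at a point $x$ of the link splits as $\R x\times C'$. Here $C'$ is a two-dimensional cone in $x^\perp$ calibrated by the K\"ahler form of $J_x$. So $C'$ is a sum of complex lines with positive integer multiplicities. Its density is less than $2$, so it is a single line of multiplicity one.

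By Allard's theorem \cite{Allard}, the link $\Sigma$ is a smooth closed embedded pseudoholomorphic curve of multiplicity one. Each component has area at least $4\pi$, again by monotonicity. So $\Sigma$ is connected.

\smallskip
\emph{The link is a great sphere or a torus.}
Theorem~\ref{B} shows that its genus is at most one. In genus zero, Calabi's theorem gives case (1). Assume from now on that $\Sigma$ is a torus.

\smallskip
\emph{The torus has $\lambda_1=2$.}
Suppose instead that $\lambda_1<2$. Let $m$ be the number of eigenvalues in $(0,2]$. If the eigenvalue $2$ has multiplicity at least seven, then $m\ge8$.

Otherwise the seven coordinate functions are linearly dependent, so $\Sigma$ lies in a hyperplane. Since $G_2$ is transitive on $S^6$, we may take this hyperplane to be $\C^3$. Then $\Sigma$ is special Legendrian. By Theorem~\ref{C}, the eigenvalue $2$ has multiplicity six and the number of eigenvalues in $[0,2)$ is odd. That number is at least two, hence at least three. Again $m\ge8$.

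In both cases Theorem~\ref{D} gives $\Theta(C)>1.817$, a contradiction.

\smallskip
\emph{The torus is $\mathbb T$.}
By the theorem of El Soufi and Ilias, $\Sigma$ is flat and the eigenvalue $2$ has multiplicity at most six. As before, we may apply an element of $G_2$ to make $\Sigma$ special Legendrian. No such element is needed if $C$ is already special Lagrangian.

Flatness and \eqref{tz} give $u=0$. So $\Sigma$ and $\mathbb T$ satisfy the same frame equations, and their unitary frames $(F,F_w,F_{\bar w})$ differ by a constant element of $\mathrm U(3)$. Both cones are calibrated by $\Re(dz_1\wedge dz_2\wedge dz_3)$, so this element has determinant one. This is case (2). \qed

\begin{proof}[Proof of Corollary~\ref{reg}]
A tangent cone at an interior point is a special Lagrangian or associative cone with the same density. If the density is at most $1.817$, Theorem~\ref{A} shows that this cone is a plane or a Harvey--Lawson cone, with multiplicity one. In the first case the point is smooth by Allard's theorem. In the second case we apply Simon's theorem \cite{Simon}: if one tangent cone has multiplicity one and a smooth link, then it is the unique tangent cone, and the current is smooth in a punctured neighbourhood of the point.
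\end{proof}

\end{document}
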